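\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,times}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\R}{\mathbb R}
\newcommand{\fon}{f_{\rm on}}
\newcommand{\pf}{\noindent\textit{Proof. }}
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}

\title{Covering convex bodies with sequences of homothets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A convex body $K$ of volume one in $\R^n$ is to be covered by translates of prescribed smaller copies $\la_1K,\la_2K,\ldots$ A problem going back to L.~Fejes T\'oth asks what \textit{total volume} of the copies makes this always possible. The cube requires $2^n-1$, while the known general upper bound has order $4^n\sqrt n\ln n$. We show that volume $(1/2+o(1))\,2^nn\ln n$ suffices for every convex body, and $O(2^nn)$ for every centrally symmetric one. Thus the exponential rate of the problem is exactly two. Both bounds hold on-line, when each copy must be placed before the next one is seen.
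\end{abstract}

\section{Introduction}

\textit{Coverings by homothets.} Let $K\subset\R^n$ be a convex body, that is, a compact convex set with nonempty interior. We write $|A|$ for the volume of a set $A$, and $\#A$ for its cardinality. A finite or infinite sequence of ratios $\la_i\in(0,1)$ \textit{permits a covering} of $K$ if
\[
K\subseteq\bigcup_i\,(x_i+\la_iK)
\]
for some points $x_i\in\R^n$. Define $f(K)$ as the infimum of all $V$ such that every sequence with $\sum_i\la_i^n>V$ permits a covering. The problem of estimating $f(K)$ originates with L.~Fejes T\'oth; see \cite[p.~131]{BMP}.

In the \textit{on-line} problem, the point $x_i$ may depend only on $K$ and $\la_1,\ldots,\la_i$. Let $\fon(K)$ be the infimum of all $V$ for which one such rule covers $K$ whenever $\sum_i\la_i^n>V$. Clearly, $f(K)\le\fon(K)$, and both quantities are affine invariants.

\textit{Total volume.} Meir and Moser \cite{MM} found the exact value for the cube,
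\begin{equation}
f([0,1]^n)=2^n-1. \label{cube}
\end{equation}
For an arbitrary body, Januszewski \cite{J} proved that $f(K)\le(n+1)^n-1$. Nasz\'odi \cite{N} obtained the first exponential bounds, $6^n$ in general and $3^n$ for centrally symmetric bodies. The best estimates known to us are those of Livshyts and Tikhomirov \cite{LT} (see also \cite{FNN}):
\begin{equation}
f(K)\le(1+o(1))\binom{2n}{n}n\ln n \label{old}
\end{equation}
for all bodies, and
\begin{equation}
f(K)\le(1+o(1))\,2^nn\ln n \label{oldsym}
\end{equation}
for symmetric ones. These results leave the exponential rate anywhere between $2$ and $4$.

The special case of equal ratios tending to $1$ is Hadwiger's covering problem. In that case, Gorodzha \cite{G} recently reached the rate $2$ by showing that $(1+o(1))\,2^nn\ln n$ copies suffice for every body. His overlap inequality is one of our main tools.

On-line coverings have mostly been studied for cubes, where Lassak \cite{L} proved the bound $2^n+\frac53+\frac53\,2^{-n}$. Approximating a general body by parallelotopes then gives only $\fon(K)\le n^{O(n)}$. We know of no earlier exponential bound on $\fon(K)$ valid for all bodies.

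Theorem \ref{main} improves (\ref{old}) exponentially, removes the logarithm from (\ref{oldsym}), and does both on-line. Throughout, $c_0,c_1,\ldots$ and the constants in $O(\cdot)$ are absolute.

\begin{theorem}
\label{main}Every convex body $K$ of dimension $n\ge3$ satisfies
\begin{equation}
f(K)\le\fon(K)\le\left(\frac12+\frac{\ln\ln n}{2\ln n}+\frac{c_0}{\ln n}\right)2^nn\ln n. \label{new}
\end{equation}
If $K$ is centrally symmetric, then
\begin{equation}
f(K)\le\fon(K)\le c_0\,2^nn. \label{newsym}
\end{equation}
\end{theorem}

Together with (\ref{cube}), this determines the exponential rate in both problems.

\begin{corollary}
\label{rate}With the suprema taken over all convex bodies in $\R^n$,
\[
\lim_{n\to\infty}\ \sup_K f(K)^{1/n}=\lim_{n\to\infty}\ \sup_K \fon(K)^{1/n}=2.
\]
\end{corollary}

\section{Preliminaries: greedy coverings and nested cubes}\label{s2}

We first prove the weaker bound $\fon(K)=O(2^nn\ln n)$, in a form that gives more weight to small copies. Section \ref{s3} will use it to dispose of all ratios below $0.9$.

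Every convex body $P$ contains a centrally symmetric convex body of volume at least $2^{-n}|P|$. This is Stein's observation \cite{St}: the function $z\mapsto|P\cap(z-P)|$ has integral $|P|^2$ and vanishes outside $2P$. We may therefore assume that
\begin{equation}
|K|=1,\qquad |S|\ge2^{-n},\quad\text{where } S=K\cap(-K). \label{norm}
\end{equation}
In particular, the origin is an interior point of $K$.

A \textit{rule} for a set $A$ receives copies one at a time, with ratios from a specified range, and places each of them at once. It may \textit{stop} only when $A$ is covered. We say that its \textit{cost} is at most $V$ if, on every input, the total volume that it receives before stopping (the last copy included) is at most $V$. If $(0,1)$ is split into finitely many ranges and each range has its own rule for $K$, then $\fon(K)$ is at most the sum of their costs.

We need two lemmas. The first is the dual form of \cite[Proposition 1]{G}, and we include its short proof.

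\begin{lemma}
\label{overlap}For every finite set $X\subset K$ and every $\sigma>0$, some translate of $\sigma K$ contains at least $\left(\sigma/(1+\sigma)\right)^n\#X$ points of $X$.
\end{lemma}

\pf Let $X$ be nonempty, $T=\sigma K$, and $F_\pm=\sum_{x\in X}\mathbf 1_{x\pm T}$. Then $F_-(z)$ is the number of points of $X$ in $z+T$. Both functions have integral $I=\sigma^n\#X$. They also have the same $L^2$-norm, because
\[
|(x-T)\cap(x'-T)|=|(T-x)\cap(T-x')|=|(x'+T)\cap(x+T)|.
\]
The function $F_+$ vanishes outside $(1+\sigma)K$. By the Cauchy--Schwarz inequality,
\[
I\max F_-\ge\int F_-^2=\int F_+^2\ge I^2/(1+\sigma)^n,
\]
as required. \eop

The second lemma lets several rules share one task.

\begin{lemma}
\label{share}Let $A=A_1\cup\ldots\cup A_B$, and consider $q$ disjoint ranges of ratios. Suppose that for each range and each part $A_j$ there is a rule of cost at most $V$. Then $A$ has a rule for the union of the ranges with cost at most $(B+q^2)V$.
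\end{lemma}

\pf A \textit{run} is one application of a rule to a part. Each range has at most one run in progress, and a run continues until its rule stops. Call a part \textit{finished} if some run on it has stopped. An arriving copy goes to the current run of its range. If there is none, we start a run on a part that has never been assigned or, failing that, on any unfinished part. We stop when all parts are finished.

At most $B$ runs begin on new parts. At the moment when the last new part is assigned, at most $q$ parts are unfinished. Afterwards, each range starts at most one run on each of them. So there are at most $B+q^2$ runs in total. \eop

\textit{A basic algorithm.} Give a copy $\la K$ the weight
\[
w(\la)=\left(\frac{\la}{1+\la}\right)^n.
\]
Copies with $\la>a=1/(4n^4)$ are placed greedily on a fixed net. No fixed net can serve the remaining copies, since they may be arbitrarily small and may come in any order. These copies are used to fill a system of nested cubes.

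\begin{lemma}
\label{basic}For $n\ge3$, there is an on-line rule that has covered $K$ as soon as
\begin{equation}
\sum_i w(\la_i)>c_1n\ln n. \label{weighted}
\end{equation}
\end{lemma}

\pf It is enough to treat the ranges $(a,1)$ and $(0,a]$ separately.

For the first range, put $\eta=a/(2n)$. Take a maximal set $X\subset K$ such that the bodies $x+(\eta/2)S$, $x\in X$, are disjoint. They lie in $(1+\eta/2)K$, so (\ref{norm}) gives $\#X\le(4/\eta+2)^n$. By maximality, $K\subseteq X+\eta S$.

When $\la$ arrives, choose a translate $z+(\la-\eta)K$ containing as many unmarked points of $X$ as possible. Mark these points and place the copy $z+\la K$. It contains $x+\eta S$ for every point $x$ just marked. By Lemma \ref{overlap}, the fraction of the remaining points marked at this step is at least
\[
w(\la-\eta)\ge(1-\eta/\la)^nw(\la)\ge w(\la)/2.
\]
Hence all points are marked, and $K$ is covered, once $\sum w(\la_i)>2n\ln(4/\eta+2)=O(n\ln n)$.

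For the second range, we temporarily drop (\ref{norm}) and use John's theorem (see \cite{Sch}) to choose affine coordinates with
\[
n^{-1/2}[-1,1]^n\subseteq K\subseteq n[-1,1]^n.
\]
Define
\[
s_0=n^{-2},\qquad s_\ell=2^{-\ell}s_{\ell-1},\qquad a_\ell=s_\ell/(2n^2)\qquad(\ell\ge1),
\]
so that $a_1=a$. Split $(a_{\ell+1},a_\ell]$ into $n(\ell+1)$ ranges of the form $(b,2^{1/n}b]$. By the theorem of Rogers \cite{R}, in the form given in \cite{RZ}, a convex body $Q$ can be covered by at most $\vartheta|Q-bK|/|bK|$ translates of $bK$, where
\[
\vartheta=n\ln n+n\ln\ln n+5n.
\]
If $Q$ is an axis-parallel cube of side $s_\ell$, then $|Q-bK|\le(s_\ell+2nb)^n\le es_\ell^n$. Placing successive copies at the positions of this fixed covering gives a rule for $Q$, with range $(b,2^{1/n}b]$ and cost at most $2e\vartheta s_\ell^n$.

We now define a rule $R_\ell$ for a cube of side $s_{\ell-1}$ and the whole range $(0,a_\ell]$. Divide the cube into $B=2^{n\ell}$ cubes of side $s_\ell$. Apply Lemma \ref{share} to the $n(\ell+1)$ rules just described together with $R_{\ell+1}$, so that $q\le3n\ell$. This recursion is well defined, since each copy passes through finitely many levels.

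On a given finite input, the rules $R_\ell$ with large $\ell$ receive nothing. Downward induction on $\ell$ therefore bounds the cost of $R_\ell$ by
\[
2e\vartheta s_{\ell-1}^n\prod_{k\ge\ell}\left(1+9n^2k^22^{-nk}\right)=O(\vartheta s_{\ell-1}^n).
\]
Finally, apply $R_1$ in turn to all grid cubes of side $s_0$ that meet $K$. They lie in $(1+n^{-3/2})K$ and so have total volume below $2|K|$. Thus $K$ is covered once $\sum\la_i^n$ exceeds $O(n\ln n)$. Since $w(\la)\le\la^n$, the lemma follows. \eop

\textit{Remarks.} Since $w(\la)\ge2^{-n}\la^n$, Lemma \ref{basic} already proves Corollary \ref{rate}. If all ratios are below $1/k$ for an integer $k$, it shows that volume $c_1(1+1/k)^nn\ln n$ suffices. The base $1+1/k$ is exact, because a cube needs $(k+1)^n$ such copies.

The order $n\ln n$ in (\ref{weighted}) is also exact. Indeed, taking equal ratios $\la\to0$ shows that the right side is at least the translative covering density of $\R^n$ by $K$. According to \cite{O}, this density has order $n\ln n$ for some bodies.

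\section{New covering algorithm for large copies}\label{s3}

\textit{Covering design.} In this section, $n\ge40$, all ratios lie in $[0.9,1)$, and (\ref{norm}) holds. We take
\begin{equation}
\eps=\frac1{n\ln n}\ \text{ for bound (\ref{new})},\qquad \eps=\frac1n\ \text{ for bound (\ref{newsym})}. \label{eps}
\end{equation}
After rescaling, our task is to cover $K_\eps=(1-\eps)K$ with the copies $(1-\eps)\la_iK$. To each ratio $\la$ we attach the parameters
\begin{equation}
\rho=(1-\eps)\la,\qquad \delta=\tfrac43(1-\rho),\qquad \sigma=1-\delta, \label{par}
\end{equation}
so that $\frac34\sigma+\frac14=\rho$. The algorithm has three steps.

A. Before any copy arrives, choose a finite set $\Lambda\subset K_\eps$ such that
\begin{equation}
K_\eps\subseteq\bigcup_{y\in\Lambda}\left(\tfrac34y+\tfrac14K\right). \label{cells}
\end{equation}
We call $\frac34y+\frac14K$ the \textit{cell} of $y$. Initially, all points of $\Lambda$ are unmarked.

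B. When $\la$ arrives, choose a translate $z+\sigma K$ that contains the largest number of unmarked points, and mark them. For bound (\ref{newsym}), the points are counted with weights specified below.

C. Place the copy $\frac34z+\rho K$. It contains the cell of every point just marked, because
\[
\tfrac34(z+\sigma K)+\tfrac14K=\tfrac34z+\rho K.
\]
Stop when all points are marked. By (\ref{cells}), the body $K_\eps$ is then covered.\medskip

\textit{Outline of the proof.} The cost of a greedy algorithm is proportional to the logarithm of the size of its net. A net with cells $y+\eps S$ needs about $\eps^{-n}$ points, and this gives the factor $n\ln n$.

1. The cells in (\ref{cells}) are large, so far fewer of them are needed. Lemmas \ref{vol} and \ref{net} give a net of about $\eps^{-n/2}$ points, which accounts for the factor $1/2$ in (\ref{new}). A net of this size also underlies Dumer's halving of the Rogers bound for balls \cite{D}.

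2. The price is that Step B uses the shrunken copy $\sigma K$. Estimate (\ref{price}) shows that it still marks a fraction of nearly $2^{-n}\la^n$ of the remaining points.

3. Lemma \ref{net} also sorts the points of the net by the volume of the largest symmetric subset of $K$ centered at them. Points for which this volume is small are few. For a symmetric body, Lemma \ref{gain} shows that the other points are easier to mark. Weighting the points accordingly removes the logarithm.\medskip

\textit{Main proofs.} For an interior point $y$ of $K$, let
\[
M(y)=(K-y)\cap(y-K),\qquad m(y)=|M(y)|^{1/n}.
\]
Thus $y+M(y)$ is the Macbeath region of $y$. If $y\in K_\eps$, then $M(y)\supseteq\eps S$, and so
\begin{equation}
\eps/2\le m(y)\le1. \label{range}
\end{equation}
We use a standard property of these regions (cf.\ \cite{ELR}). If $0<t<1$ and $u\in tM(y)$, then
\begin{equation}
(1-t)M(y)\subseteq M(y+u)\subseteq(1+t)M(y). \label{mac}
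\end{equation}
The first inclusion follows from the convexity of $M(y)$. For the second, let $v\in M(y+u)$ and write
\[
y\pm\frac v{1+t}=\frac1{1+t}\,(y+u\pm v)+\frac t{1+t}\left(y-\frac ut\right)\in K.
\]

The next two lemmas count Macbeath regions by polarity. This method, and the resulting order $\eps^{-n/2}$, come from work on approximation by polytopes \cite{NNR,AAFM,AFM}. We prove the version that we need.

Let $\omega$ be the square of the volume of the Euclidean unit ball, and let $Q^\circ$ denote the polar body of $Q$. The Bourgain--Milman inequality \cite{BM} and the Blaschke--Santal\'o inequality (see \cite{Sch}) state that every origin-symmetric convex body $Q$ satisfies
\begin{equation}
\beta^n\omega\le|Q|\,|Q^\circ|\le\omega, \label{polar}
\end{equation}
where $\beta>0$ is an absolute constant. We also use the Rogers--Shephard inequality $|P-P|\le4^n|P|$, valid for all convex bodies \cite{RS}.

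\begin{lemma}
\label{vol}For any $0<\eps<1$ and $r>0$, the set $A=\{y\in K_\eps: m(y)\le r\}$ has volume
\[
|A|\le(c_2r^2/\eps)^n.
\]
\end{lemma}

\pf For $\theta\in\R^n$, let $h(\theta)=\max_{x\in K}\langle\theta,x\rangle$, and define the cap
\[
C(\theta)=\{x\in K:\langle\theta,x\rangle\ge h(\theta)-1\}.
\]
We show that every point of $A$ lies in many caps of small volume.

Fix $y\in A$ and put $P=(K-y)^\circ$. Since $K-y\supseteq\eps S$, we have $P\subseteq S^\circ/\eps$. Next, $M(y)^\circ$ is the convex hull of $P\cup(-P)$, and so lies in $P-P$. Hence
\[
|P|\ge4^{-n}|M(y)^\circ|\ge\left(\beta/(4r)\right)^n\omega.
\]
By Stein's observation, $P$ contains a set $\theta_0+2Q$, where $Q$ is an origin-symmetric convex body with
\begin{equation}
|Q|\ge4^{-n}|P|\ge\left(\beta/(16r)\right)^n\omega. \label{Q}
\end{equation}

Take any $\theta\in\theta_0+Q$. Since $\theta\in P$, we have $y\in C(\theta)$. For $x\in C(\theta)$ and $\xi\in Q$,
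\[
\langle\theta,x-y\rangle\ge-1,\qquad\langle\theta+\xi,x-y\rangle\le1,
\]
where the second inequality holds because $\theta+\xi\in P$. Thus $\langle\xi,x-y\rangle\le2$, which means that $C(\theta)\subseteq y+2Q^\circ$. By (\ref{polar}) and (\ref{Q}),
\[
|C(\theta)|\le v=(32r/\beta)^n.
\]

Now consider all pairs $(y,\theta)\in A\times(S^\circ/\eps)$ with $y\in C(\theta)$ and $|C(\theta)|\le v$. We estimate the measure of this set in two ways. Since $|S^\circ|\le2^n\omega$ by (\ref{norm}) and (\ref{polar}), we obtain
\[
|A|\left(\beta/(16r)\right)^n\omega\le|S^\circ/\eps|\,v\le(2/\eps)^n\omega\,(32r/\beta)^n.
\]
This proves the lemma with $c_2=1024/\beta^2$. \eop

\begin{lemma}
\label{net}There is a finite set $\Lambda\subset K_\eps$ that satisfies (\ref{cells}) and such that, for every $r>0$,
\begin{equation}
\#\{y\in\Lambda: r/2<m(y)\le r\}\le\min\left\{(16/r)^n,\ (c_3r/\eps)^n\right\}. \label{count}
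\end{equation}
\end{lemma}

\pf Take a maximal set $\Lambda\subset K_\eps$ for which the bodies $y+M(y)/8$ are disjoint. They lie in $K$, so $\Lambda$ is finite by (\ref{range}).

Let $x\in K_\eps$. By maximality, $x+M(x)/8$ meets $y+M(y)/8$ for some $y\in\Lambda$, say at a point $p$. Then (\ref{mac}) gives
\[
\tfrac78M(y)\subseteq M(p)\subseteq\tfrac98M(x).
\]
Therefore $x-y\in\left(\frac18+\frac9{56}\right)M(x)=\frac27M(x)$, and the point $x'=x+3(x-y)$ belongs to $K$. Since $x=\frac34y+\frac14x'$, we obtain (\ref{cells}).

Now let $y\in\Lambda$ and $r/2<m(y)\le r$. The body $y+M(y)/8$ has volume at least $(r/16)^n$. Comparison with $|K|=1$ gives the first bound in (\ref{count}). This body also lies in $\frac78y+\frac18K\subseteq K_{\eps/2}$, and $m\le2r$ on it by (\ref{mac}). By Lemma \ref{vol}, all such bodies together have volume at most $(8c_2r^2/\eps)^n$. This gives the second bound with $c_3=128c_2$. \eop

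By (\ref{range}), the values $r=1,1/2,1/4,\ldots$ divide $\Lambda$ into at most $\log_2(4/\eps)$ nonempty classes. Bounding the minimum in (\ref{count}) by the geometric mean, we find
\begin{equation}
\#\Lambda\le(16c_3/\eps)^{n/2}\log_2(4/\eps). \label{size}
\end{equation}

We next estimate the loss in Step B. We have $1-\rho\le(1-\la)+\eps\le1/8$, so that $\sigma\ge5/6$. Hence
\[
\left(\frac\sigma{1+\sigma}\right)^n=2^{-n}\left(1+\frac\delta{2\sigma}\right)^{-n}\ge2^{-n}e^{-0.6n\delta},
\qquad
\la^n\le e^{-n(1-\la)}\le e^{-0.75n\delta+n\eps}.
\]
Combining these inequalities gives
\begin{equation}
\left(\frac\sigma{1+\sigma}\right)^n\ge2^{-n}\la^n\exp\{0.15n\delta-n\eps\}. \label{price}
\end{equation}

\begin{lemma}
\label{gain}Let $K=-K$ and $\eps=1/n$. For every $\la\in[0.9,1)$, there is a random point $z$ such that, for all $y\in K_\eps$,
\[
\Pr\{y\in z+\sigma K\}\ge2^{-n}\la^n\,\frac{1+nm(y)}{80}.
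\]
\end{lemma}

\pf With probability $1/2$, choose $z$ uniformly in $(1+\sigma)K$; otherwise choose it uniformly in $\sigma K$. Write $m=m(y)$. It suffices to show that one of these two distributions gives probability at least $2^{-n}\la^n(1+nm)/40$.

Suppose that $m<2\delta$. Since $y-\sigma K\subseteq(1+\sigma)K$, the first distribution gives probability $(\sigma/(1+\sigma))^n$. By (\ref{price}), this is at least
\[
2^{-n}\la^ne^{-1}(1+0.075\,nm)\ge2^{-n}\la^n(1+nm)/40.
\]

Suppose that $m\ge2\delta$. For $u\in M(y)$, both $u+y$ and $u-y$ lie in $K$; here we use $K=-K$. Therefore
\[
\tfrac12y+\left(\sigma-\tfrac12\right)K+\tfrac12M(y)\subseteq\sigma K\cap(y+\sigma K).
\]
By the Brunn--Minkowski inequality, the left side has volume at least $(\sigma-1/2+m/2)^n$. Dividing by $\sigma^n$, we see that the second distribution gives probability at least
\[
2^{-n}\left(1+\frac{m-\delta}\sigma\right)^n\ge2^{-n}\left(1+\frac{nm}2\right),
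\]
which is more than we need. \eop

\noindent\textit{Proof of Theorem \ref{main}.} For $n<40$, both bounds follow from Lemma \ref{basic} if $c_0$ is large enough. Let $n\ge40$. We send all copies with $\la<0.9$ to the rule of Lemma \ref{basic}. For these copies, $\la^n\le1.9^nw(\la)$, so their cost is at most
\[
1.9^nc_1n\ln n+1=O(2^n).
\]
It remains to bound the cost of Steps A--C, with the net of Lemma \ref{net}.

For an arbitrary body, take $\eps=1/(n\ln n)$. By Lemma \ref{overlap} and (\ref{price}), a copy of ratio $\la$ marks at least the fraction $e^{-1/\ln n}2^{-n}\la^n$ of the remaining points. So the cost is at most
\[
e^{1/\ln n}\,2^n\ln\#\Lambda+1.
\]
By (\ref{size}), $\ln\#\Lambda\le\frac n2(\ln n+\ln\ln n)+O(n)$. Since $e^{1/\ln n}\le1+2/\ln n$, we obtain (\ref{new}).

For a symmetric body, put the origin at its center and take $\eps=1/n$. Let
\[
\gamma(y)=1+nm(y),\qquad p_i=2^{-n}\la_i^n/80,\qquad L=2c_3n,
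\]
where $\la_1,\la_2,\ldots$ now denote the ratios in $[0.9,1)$. Let $U_i$ be the set of points left unmarked after $i$ copies, and define
\[
\Phi_i=\sum_{y\in U_i}\exp\{\gamma(y)(p_1+\ldots+p_i-L)\}.
\]
By (\ref{count}), the class $r/2<m(y)\le r$ contributes to $\Phi_0$ at most
\[
(c_3nr)^n\exp\{-L-c_3n^2r\}\le e^{-L}.
\]
Thus $\Phi_0\le e^{-L}\log_2(4n)<1$.

In Step B, we choose $z$ so as to minimize $\Phi_i$. This choice is on-line, and the minimum exists because $\Lambda$ is finite. For the random $z$ of Lemma \ref{gain}, each term of $\Phi_{i-1}$ is multiplied on average by at most
\[
(1-p_i\gamma(y))\,e^{p_i\gamma(y)}\le1.
\]
Hence $\Phi_i\le\Phi_{i-1}<1$ for all $i$. Once $p_1+\ldots+p_i\ge L$, any unmarked point would contribute at least $1$ to $\Phi_i$, so none is left. The cost is therefore at most $80\cdot2^nL+1$, which proves (\ref{newsym}). \eop

\emph{Further directions.} Our bounds settle the exponential rate but not the exact order of growth. A factor of order $n\ln n$ remains between (\ref{cube}) and (\ref{new}), and a factor of order $n$ remains for symmetric bodies. This gap is caused entirely by ratios very close to $1$. Indeed, for large $n$, Lemma \ref{basic} shows that volume $2^n-1$ suffices for every body whenever all $\la_i\le1-(3\ln n)/n$. Closing the gap is likely to be difficult, since any $K$ can be covered by $\lfloor f(K)\rfloor+1$ smaller homothets, and so a bound $f(K)=O(2^n)$ would give Hadwiger's conjecture up to a constant factor. A more modest goal is to extend (\ref{newsym}) to all convex bodies. Symmetry enters our proof only through Lemma \ref{gain}.

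\end{document}
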